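\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Hn{\mathcal H^n}
\def\Y{\mathcal Y}
\def\E{\mathcal E}
\def\vol{\mathrm{vol}}
\def\diam{\mathrm{diam}}
\def\inte{\mathrm{int}\,}
\def\eps{\varepsilon}

\begin{document}
\title{Remainder estimates in the Weyl law for the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Weyl law for the volume spectrum $\{\omega_p(M)\}_{p\in\N}$ of a compact Riemannian $(n+1)$-manifold holds with remainder $O(p^{1/(3n+3)})$. The remainder is $O(\log p)$ for Lipschitz domains and is bounded for polyhedra and closed flat manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n+1\geq 2$. For the eigenvalues of the Laplacian, the size of the error in Weyl's law is classical. The number $\sqrt{\lambda_p}$ differs from its leading term, a multiple of $p^{1/(n+1)}$, by $O(1)$ when $M$ is closed (Avakumovi\'c, Levitan, H\"ormander \cite{hormander}). Courant \cite{courant} had earlier obtained $O(\log p)$ for Euclidean domains by cutting them into cubes.

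The volume spectrum $\{\omega_p(M)\}_{p\in\N}$ is Gromov's non-linear counterpart of this sequence. The $p$-width $\omega_p(M)$ is the min-max value of the area over $p$-sweepouts of $M$ by mod $2$ hypersurfaces (see Section \ref{widths}). Gromov \cite{gromov} and Guth \cite{guth} found its order of growth. Liokumovich, Marques, and Neves \cite{lmn} proved the Weyl law conjectured by Gromov: there is $a(n)>0$ such that
$$\E_p(M):=\omega_p(M)-a(n)\vol(M)^{\frac n{n+1}}p^{\frac1{n+1}}=o\big(p^{\frac1{n+1}}\big).$$
Their theorem has been extended to $1$-cycles by Guth and Liokumovich \cite{gl} and Staffa \cite{staffa}, to every codimension by Wu \cite{wu}, and to anisotropic integrands by De Rosa and Halavati \cite{dh}. These results concern the leading term.

The remainder $\E_p$ is understood for a few surfaces whose widths can be computed exactly. Chodosh and Mantoulidis \cite{cm} showed that $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$, so that $a(1)=\sqrt\pi$ and $\E_p(S^2)$ is bounded but does not converge; see \cite{marxkuo} for the hemisphere. Sun \cite{sun} computed the widths of flat $2$-tori and their finite quotients, and announced a four-term expansion for them. We know of no earlier rate of convergence for a general surface, or for any manifold with $n\geq 2$, including the cube. We prove the following.

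\subsection{Weyl Law with remainder}\label{main1}
{\em For every compact connected Riemannian manifold $(M^{n+1},g)$, with or without boundary, there is $C=C(M,g)$ such that for all $p\in\N$
$$\Big|\omega_p(M)-a(n)\vol(M)^{\frac n{n+1}}p^{\frac1{n+1}}\Big|\leq C\,p^{\frac1{3(n+1)}}.$$}

In the absence of curvature we recover the orders of the linear theory. By a polyhedron we mean a connected Lipschitz domain that is a finite union of simplices.

\subsection{Weyl Law with remainder for flat spaces}\label{main2}
{\em
\begin{itemize}
\item[(i)] The unit cube satisfies $-5(n+1)\leq\E_p(I^{n+1})\leq0$ for all $p\in\N$.
\item[(ii)] If $M$ is a polyhedron in $\R^{n+1}$ or a closed connected flat manifold, then $\E_p(M)=O(1)$.
\item[(iii)] If $\Omega\subset\R^{n+1}$ is a compact connected Lipschitz domain, then $\E_p(\Omega)=O(\log p)$.
\end{itemize}}
\medskip

The upper bound in (i) is implicit in \cite{lmn}. With the lower bound, each width of the cube determines $a(n)$ up to an explicit error.

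The order in (ii) cannot be replaced by $o(1)$. Indeed, Sun's formula \cite{sun} gives $\omega_p(I^2)\leq\pi\rho/2$ whenever the closed quarter disc of radius $\rho$ contains more than $p$ integer points. There are $\pi\rho^2/4+\rho+o(\rho)$ such points, and so $\limsup\E_p(I^2)\leq-1$.

The method also gives two statements with bounded error for arbitrary metrics. The round sphere shows that the error in the first one is optimal.

\subsection{Theorem}\label{main3}
{\em For $M$ as in Theorem \ref{main1} there are $C=C(M,g)$ and a concave function $\varphi$ such that $|\omega_p(M)-\varphi(p)|\leq C$ for all $p\in\N$. Moreover, every connected Riemannian cover $\tilde M\to M$ of finite degree $k$ satisfies
$$|\omega_{kp}(\tilde M)-k\,\omega_p(M)|\leq Ck\quad\mbox{for all }p\in\N.$$}

\subsection{Overview of proof}

In \cite{lmn} the limit for the cube comes from the Lusternik--Schnirelmann inequality, which says that widths are superadditive. Superadditivity alone gives no rate. A rate requires an inequality in the opposite direction, that is, a way to combine efficient sweepouts of the pieces into an efficient sweepout of the whole with many more parameters.

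We therefore work with a different quantity. Fix a price $\mu>0$ for each parameter. Consider compatible sequences $c_0,c_1,c_2,\ldots$ in which $c_j$ is a $j$-sweepout, and let $\Upsilon_\mu$ be the infimum of
$$\max_j\,\big\{(\mbox{largest area in }c_j)-\mu j\big\}.$$
Such sequences are the cycles of a filtered complex whose homology has rank one. A K\"unneth formula shows that $\Upsilon_\mu$ is additive when a region is cut into pieces, up to the area of the cut. Hence $\Upsilon_\mu(P)=\theta\mu^{-1/n}\vol(P)+O(\Hn(\partial P))$, uniformly in $\mu$, for every convex polytope $P$ that tiles space.

The main step is to return to the widths. Clearly $\omega_p\leq\Upsilon_\mu+\mu p$, and we prove that
$$\omega_p=\inf_{\mu>0}\,(\Upsilon_\mu+\mu p)+O(1).$$
For this we bound the extra area needed to fill a boundary in the complex. This quantity, the depth, behaves like a maximum under cutting, whereas $\Upsilon_\mu$ behaves like a sum. Repeated bisection thus bounds it independently of $\mu$. A connectedness argument in $\mu$ then gives the formula above.

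Finally, a curved manifold is cut into simplices of size $r$ that are flat up to a factor $1+O(r^2)$. The cut has area $O(1/r)$, so $|\E_p|\leq C(r^2p^{1/(n+1)}+1/r)$, and we optimize in $r$.

Several ingredients come from elsewhere. Gluing hypersurfaces at the cost of the area of the cut is from \cite[Section 4]{lmn}, and the tiling argument goes back to P\'olya \cite{polya}. The complex is the Tate complex of an involution, familiar in Floer theory (see \cite{seidel}). The invariant $\Upsilon_\mu$ is modelled on the knot invariant of Ozsv\'ath, Stipsicz, and Szab\'o \cite{oss}, and the depth is a variant of Usher's boundary depth \cite{usher}. Product formulas for invariants of this kind appear in \cite{ep,usher}. We prove the versions that we need.

\subsection{Some questions}

The natural conjecture is that $\E_p(M)=O(1)$ for every smooth compact $M$, as holds for the Laplacian and, by work of Edtmair \cite{edtmair}, for the ECH capacities of smooth domains in $\R^4$. We do not prove this. The loss in Theorem \ref{main1} comes only from the approximation by flat simplices. The conjecture would follow if the quantity $R_\mu$ of Section \ref{domains} were bounded in $\mu$ on curved simplices.

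A second question is to find a rate in higher codimension. Our argument uses that the cycle space is the quotient of a contractible space by an involution, and does not apply there.
\medskip

Section \ref{setup} contains the definitions, and Section \ref{algebra} the algebra. In Section \ref{duality.section} we prove the additivity of $\Upsilon_\mu$ and its relation to the widths. Theorem \ref{main2} is proved in Section \ref{domains}, and Theorems \ref{main1} and \ref{main3} in Section \ref{manifolds}.

\section{Definitions and setup}\label{setup}

All chains and (co)homology groups have coefficients in $\Z_2$, and $\eps$ denotes the augmentation. The Euclidean metric is $g_0$. The space $M$ is either a compact connected smooth Riemannian manifold or a compact connected Lipschitz domain in $\R^{n+1}$.

\subsection{Widths}\label{widths}

Let $u$ be a measurable function with values $\pm1$ on an open subset of a Riemannian manifold. We write $\|\partial u\|$ for the restriction of $\Hn$ to the essential boundary of $\{u=1\}$ in that open set. By Federer's criterion \cite[4.5.6, 4.5.11]{federer}, this measure is finite exactly when $\{u=1\}$ has finite perimeter, and it is then the perimeter measure.

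The functions $u$ on $\inte M$ with finite perimeter, with the $L^1$ topology, form a double cover of the zero component of the space of relative mod $2$ $n$-cycles in $M$, with the flat topology. The deck transformation is $u\mapsto-u$, the cover is classified by the generator $\bar\lambda$ of the cohomology ring, and the cycle below $u$ has mass $\|\partial u\|(\inte M)$. See \cite[Proposition 2.4 and Section 4]{lmn} and \cite[Section 5]{mn}.

A {\em $p$-sweepout} is therefore given by a double cover $\tilde X\to X$ of a finite cubical complex whose class $\lambda\in H^1(X)$ has $\lambda^p\neq0$, together with an odd $L^1$-continuous map $x\mapsto u_x$ on $\tilde X$. It has {\em no concentration of mass} if $\sup_{x,y}\|\partial u_x\|(B_r(y))\to0$ as $r\to0$. The width $\omega_p(M)$ is the infimum of $\sup_x\|\partial u_x\|(\inte M)$ over the $p$-sweepouts with this property.

By \cite[Corollary 2.13]{lmn}, the infimum does not change if we use only sweepouts that are continuous in the mass norm. For these, $x\mapsto\|\partial u_x\|$ is continuous in total variation.

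We use the following classical description of the condition $\lambda^p\neq0$ (compare \cite{yang}).

\subsection{Lemma}\label{smith}
{\em Let $T$ be a free involution of a Hausdorff space $Y$, and let $\lambda\in H^1(Y/T)$ be the class of the double cover. Then $\lambda^p\neq0$ if and only if there are singular $j$-chains $c_j$ in $Y$, $0\leq j\leq p$, with
\begin{equation}\label{ladder}
\eps(c_0)=1,\qquad\partial c_j=(1+T)c_{j-1}\quad(1\leq j\leq p).
\end{equation}}
\begin{proof}
The transfer and the projection $c\mapsto\bar c$ form an exact sequence of singular complexes $0\to S_*(Y/T)\to S_*(Y)\to S_*(Y/T)\to0$, whose connecting homomorphism is the cap product with $\lambda$. Thus \eqref{ladder} implies that the $\bar c_j$ are cycles with $[\bar c_{j-1}]=\lambda\frown[\bar c_j]$, and $\langle\lambda^p,\bar c_p\rangle=1$. Conversely, lift a cycle on which $\lambda^p$ is nonzero to a chain $c_p$, and obtain $c_{p-1},\ldots,c_0$ by exactness.
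\end{proof}

\subsection{Regions}

A subset of $\R^{n+1}$ is {\em polyhedral} if it lies in the Boolean algebra generated by the closed half-spaces. A {\em region} is a nonempty bounded open polyhedral set $U$, with a smooth metric $g$ that is bounded above and below by positive multiples of $g_0$. It has finitely many components, and each is a region. We call $U$ {\em Euclidean} if $g=g_0$.

Perimeter is only lower semicontinuous in $L^1$, so we carry along a measure that dominates it. Let $\Y(U)$ be the set of pairs $(u,m)$, where $u\in L^1(U;\{\pm1\})$ and $m$ is a finite non-atomic Borel measure on $U$ with $m\geq\|\partial u\|$. We give $\Y(U)$ the coarsest topology for which $u\in L^1$ is continuous and $m(A\cap U)$ is continuous for every polyhedral set $A$. This topology is Hausdorff. Set
$$T(u,m)=(-u,m),\qquad F(u,m)=m(U).$$
Then $T$ is a free involution and $F$ is continuous. Let $w_p(U)$ be the infimum of the numbers $L$ for which $\{F\leq L\}$ contains chains satisfying \eqref{ladder}.

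In the next proposition $N$ is $\inte M$, or $\R^{n+1}$ if $M$ is a Lipschitz domain. A {\em placement} of $U$ is an injective local isometry $\phi:U\to N$ that is bi-Lipschitz on each component.

\subsection{Proposition}\label{placement}
{\em Let $\phi$ be a placement of $U$ and set $\Sigma=\inte M\setminus\phi(U)$. Then $\omega_p(M)\leq w_p(U)+\Hn(\Sigma)$. If $\phi(U)\subset M$, then also $w_p(U)\leq\omega_p(M)$.}
\begin{proof}
Identify $U$ with $\phi(U)$. If $U\subset M$, a mass-continuous $p$-sweepout gives the continuous equivariant map $x\mapsto(u_x|_U,\|\partial u_x\|\llcorner U)$ from $\tilde X$ to $\Y(U)$. Pushing forward the chains of Lemma \ref{smith} proves the second claim.

For the first, assume that $\Hn(\Sigma)<\infty$ and let $L>w_p(U)$. By Lemma \ref{smith}, $\lambda^p$ is nonzero on some singular cycle in $\{F\leq L\}/T$. Its class is carried by a map from a finite simplicial complex $X$, and $X$ is homeomorphic to a cubical subcomplex of a cube. Pulling back the cover, we obtain an equivariant map $x\mapsto(u_x,m_x)$ on $\tilde X$. The functions $u_x$ are defined almost everywhere on $M$, and on $\inte M$ they satisfy
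$$\|\partial u_x\|\leq m_x+\Hn\llcorner\Sigma.$$
So they form a $p$-sweepout with mass at most $L+\Hn(\Sigma)$.

It remains to exclude concentration of mass. Let $\xi_k(x)$ be the largest $m_x$-measure of a half-open dyadic cube of side $2^{-k}$. The functions $\xi_k$ are continuous, and they decrease to $0$ because each $m_x$ is finite and non-atomic. By Dini's theorem the convergence is uniform. This suffices, since $\phi$ is bi-Lipschitz on each component and $\Hn\llcorner\Sigma$ is a fixed finite non-atomic measure.
\end{proof}

\section{Filtered Tate complexes}\label{algebra}

\subsection{The invariant $\Upsilon_\mu$}

A {\em filtered complex} $V$ is a nonnegatively graded augmented chain complex over $\Z_2$ with the following data:
\begin{itemize}
\item a homogeneous basis, permuted by a chain involution $T$ with $\eps T=\eps$;
\item a $T$-invariant {\em level} $\ell\geq0$ on the basis, such that $\ell(\partial c)\leq\ell(c)$.
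\end{itemize}
Here the level of a chain is the largest level of its terms, and $\ell(0)=-\infty$. The main example is $S_*(\Y(U))$, with $\ell(\sigma)=\max F\circ\sigma$. A tensor product carries the involution $T\otimes T$ and the level $\ell(\sigma_1\otimes\sigma_2)=\ell(\sigma_1)+\ell(\sigma_2)$.

Fix $\mu>0$ and a variable $t$ of degree $-1$. For $k\in\Z$, let $\hat V_k$ be the space of series
$$z=\sum_{j\geq-k}c_jt^j,\qquad c_j\in V_{k+j},\qquad\ell(c_j)-\mu j\to-\infty,$$
and set $\ell_\mu(z)=\max_j(\ell(c_j)-\mu j)$. Since $\ell\geq0$, any series of elements of $\hat V_k$ whose levels tend to $-\infty$ converges in $\hat V_k$. The map
$$d=\partial+t(1+T)$$
satisfies $d^2=0$ and does not raise $\ell_\mu$. The complex $\Z_2$, in degree $0$ and level $0$, gives $\Lambda=\Z_2[t,t^{-1}]$. The augmentation extends to $\eps:\hat V\to\Lambda$, with $\eps d=0$. Define
$$\Upsilon_\mu(V)=\inf\{\ell_\mu(z):z\in\hat V_0,\ dz=0,\ \eps(z)=1\}.$$
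For $z\in\hat V_0$, the conditions $dz=0$ and $\eps(z)=1$ say that \eqref{ladder} holds for every $p$. Looking at the coefficient of $t^0$ we see that
\begin{equation}\label{positive}
\ell_\mu(z)\geq0\quad\mbox{for every }z\in\hat V_0\mbox{ with }\eps(z)=1.
\end{equation}
In particular $\Upsilon_\mu\geq0$.

\subsection{Depth}

An {\em operator} is a homogeneous $\Lambda$-linear map $A$ between such spaces with
$$\ell_\mu(A):=\sup_{z\neq0}\,\big(\ell_\mu(Az)-\ell_\mu(z)\big)<\infty.$$
It is determined by its values on the basis, and the supremum may be computed on the basis. Any values of the right degrees for which that supremum is finite define an operator. The level of a sum of operators is at most the largest of their levels. The level of a composition or of a tensor product is at most the sum of the levels. We write $[A,B]=AB+BA$.

A {\em contraction} of $V$ is a triple $(e,f,H)$. Here $e\in\hat V_0$ is a cycle with $\eps(e)=1$, $f:\hat V\to\Lambda$ is an operator of degree $0$ with $fd=0$, and $H:\hat V\to\hat V$ is an operator of degree $1$ with
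$$[d,H]=1+ef,$$
where $ef$ denotes $z\mapsto f(z)e$. Applying $\eps$ shows that $f=\eps$ on cycles. Therefore
\begin{equation}\label{pinch}
-\ell_\mu(f)\leq\Upsilon_\mu(V)\leq\ell_\mu(e).
\end{equation}
We call $\ell_\mu(e)+\ell_\mu(f)\geq0$ the {\em defect} of the contraction.

The {\em depth} $\beta_\mu(V)\in[0,\infty]$ is the infimum of the $b\geq0$ with the following property: for every $\eta>0$ there is a contraction with defect at most $\eta$ and $\ell_\mu(H)\leq b$.

The first lemma trades defect for depth. It prevents the defects from adding up over many pieces.

\subsection{Lemma}\label{reset}
{\em If $V$ has a contraction with defect at most $\gamma$ and $\ell_\mu(H)\leq b$, where $b\geq0$, then $\beta_\mu(V)\leq b+\gamma$.}
\begin{proof}
Write $\Upsilon=\Upsilon_\mu(V)$ and let $\eta>0$. Choose a cycle $e'\in\hat V_0$ with $\eps(e')=1$ and $\ell_\mu(e')\leq\min\{\ell_\mu(e),\Upsilon+\eta\}$.

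The augmentation vanishes on the cycles in the subspace $\{\ell_\mu<\Upsilon\}$ of $\hat V_0$. So there is a linear functional $f'$ on $\hat V_0$ that vanishes on this subspace and equals $\eps$ on all cycles. Its $\Lambda$-linear extension satisfies $f'd=0$ and $\ell_\mu(f')\leq-\Upsilon$.

From $[d,H]=1+ef$ we get $dHe'=e'+e$ and $f'Hd=f'+f$. Hence
$$H'=H+(He')f+e'(f'H)$$
satisfies $[d,H']=1+ef+(e'+e)f+e'(f'+f)=1+e'f'$. The contraction $(e',f',H')$ has defect at most $\eta$, and $\ell_\mu(H')\leq b+\max\{\gamma,\eta\}$.
\end{proof}

\subsection{Lemma}\label{transfer}
{\em Let $A:V\to V'$ and $B:V'\to V$ be chain maps preserving the augmentation, and let $[\partial,K]=1+BA$. Suppose that $A,B,K$ commute with $T$ and raise $\ell$ by at most $a$, $b$, $a+b$, respectively, where $a,b\geq0$. Then
$$\Upsilon_\mu(V')-a\leq\Upsilon_\mu(V)\leq\Upsilon_\mu(V')+b,\qquad\beta_\mu(V)\leq\beta_\mu(V')+2(a+b).$$}
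\begin{proof}
The maps $A$ and $B$ commute with $d$, which gives the first claim. Also $[d,K]=1+BA$. So if $(e,f,H)$ is a contraction of $V'$, then $(Be,fA,BHA+K)$ is a contraction of $V$. Its defect is larger by at most $a+b$, and its homotopy has level at most $\max\{\ell_\mu(H),0\}+a+b$. Now apply Lemma \ref{reset}.
\end{proof}

\subsection{K\"unneth Formula}\label{kunneth}
{\em If $V_1$ and $V_2$ have finite depth, then
$$\Upsilon_\mu(V_1\otimes V_2)=\Upsilon_\mu(V_1)+\Upsilon_\mu(V_2),\qquad\beta_\mu(V_1\otimes V_2)\leq\max_i\beta_\mu(V_i).$$}
\begin{proof}
The involution $\sigma_1\otimes\sigma_2\mapsto\sigma_1\otimes T^{\deg\sigma_1}\sigma_2$ preserves levels and the augmentation. It conjugates $d$ to
$$D=\partial\otimes T+1\otimes\partial+t(1+T\otimes T)=d_1\otimes T+1\otimes d_2,$$
where $d_i$ is the differential of $\hat V_i$. So we may work with $D$.

Let $(e_i,f_i,H_i)$ be contractions with defect at most $\eta$, and set $P_i=e_if_i$. Then $d_iP_i=P_id_i=0$ and $\ell_\mu(P_i)\leq\eta$. Since $T$ commutes with $d_2$,
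$$[D,H_1\otimes T]=(1+P_1)\otimes1,\qquad[D,P_1\otimes H_2]=P_1\otimes(1+P_2).$$
These add up to $1+P_1\otimes P_2$. Thus
$$(e_1\otimes e_2,\ f_1\otimes f_2,\ H_1\otimes T+P_1\otimes H_2)$$
is a contraction. Its defect is at most $2\eta$, and its homotopy has level at most $\max_i\ell_\mu(H_i)+\eta$. Letting $\eta\to0$ gives the bound on the depth and, by \eqref{pinch}, the formula for $\Upsilon_\mu$.
\end{proof}

The last lemma is a case of the homological perturbation lemma \cite{crainic}. The map $h$ need not commute with $T$.

\subsection{Lemma}\label{perturb}
{\em Suppose that $[\partial,h]=1+x_0\eps$, where $x_0\in V_0$ has $\eps(x_0)=1$ and $\ell(x_0)=0$, and $h:V\to V$ has degree $1$ and raises $\ell$ by at most $b$. If $0\leq b<\mu$, then $\Upsilon_\mu(V)=0$ and $\beta_\mu(V)\leq b$.}
\begin{proof}
Set $\tau=t(1+T)$. Then $\tau^2=0$, $[d,\tau]=0$, $\eps\tau=0$, and $\ell_\mu(\tau)\leq-\mu$. The operators $h\tau$ and $\tau h$ have negative level. So $1+h\tau$ and $1+\tau h$ have inverses of level at most $0$, given by geometric series. Put
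$$H=(1+h\tau)^{-1}h=h(1+\tau h)^{-1},\qquad e=(1+h\tau)^{-1}x_0.$$
We compute
\begin{align*}
(1+h\tau)[d,H](1+\tau h)&=(1+h\tau)dh+hd(1+\tau h)=[d,h]\\
&=1+x_0\eps+[\tau,h]=(1+h\tau)(1+\tau h)+x_0\eps.
\end{align*}
Hence $[d,H]=1+e\eps$. The left side commutes with $d$, so $de=0$. Also $\eps(e)=1$, $\ell_\mu(e)\leq0$, and $\ell_\mu(\eps)\leq0$. Thus $(e,\eps,H)$ is a contraction with defect $0$ and $\ell_\mu(H)\leq b$.
\end{proof}

\section{Additivity and duality}\label{duality.section}

For a region $U$ we write $\Upsilon_\mu(U)$ and $\beta_\mu(U)$ for the invariants of $S_*(\Y(U))$, and set $\beta(U)=\sup_\mu\beta_\mu(U)$. They are unchanged if $U$ and its metric are transported by an affine bijection. Moreover,
\begin{equation}\label{scaling}
\Upsilon_{c^n\mu}(U,c^2g)=c^n\Upsilon_\mu(U,g),\qquad\Upsilon_\mu(U,g)\leq\Upsilon_\mu(U,g')\ \mbox{ if }g\leq g'.
\end{equation}
The first relation comes from multiplying the measures by $c^n$, and the second from the inclusion $\Y(U,g')\subset\Y(U,g)$.

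\subsection{Lemma}\label{small}
{\em There is $c_n>0$ with the following property. If $U$ lies in a cube of side $\rho$, $g\leq\kappa^2g_0$, and $c_n(\kappa\rho)^n<\mu$, then $\Upsilon_\mu(U)=0$ and $\beta_\mu(U)\leq c_n(\kappa\rho)^n$.}
\begin{proof}
Let $B_s$ be the Euclidean ball of radius $s$ about the center of the cube, for $0\leq s\leq s_0=\rho\sqrt{n+1}$. Let $\nu_s$ be $\kappa^n$ times the Euclidean area measure of $U\cap\partial B_s$. Its mass is at most $b=c_n(\kappa\rho)^n$, and $\nu_0=\nu_{s_0}=0$. A sphere meets a hyperplane in a set of zero area, so $\nu_s(A)$ is continuous in $s$ for every polyhedral $A$.

Let $u_s$ be equal to $1$ on $B_s$ and to $u$ elsewhere. Then $\|\partial u_s\|\leq\|\partial u\|+\nu_s$. So $(u_s,m+\nu_s)$ is a homotopy in $\Y(U)$ from $(u,m)$ to $(1,m)$. We continue by scaling $m$ down to zero. This contracts $\Y(U)$ to the point $x_0=(1,0)$ and raises $F$ by at most $b$. The prism operator of this homotopy, together with a chain contraction of $S_*(\{x_0\})$, gives a map $h$ as in Lemma \ref{perturb}.
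\end{proof}

A {\em cutting} of $U$ is a finite family of disjoint regions $U_i\subset U$, with the induced metric, such that $\Sigma=U\setminus\bigcup U_i$ lies in finitely many hyperplanes. Its {\em cost} is $\Hn(\Sigma)$.

\subsection{Additivity Theorem}\label{additivity}
{\em Every region has finite $\Upsilon_\mu$ and $\beta_\mu$. For every cutting $\{U_i\}$ of $U$ with cost $W$,
$$\sum_i\Upsilon_\mu(U_i)\leq\Upsilon_\mu(U)\leq\sum_i\Upsilon_\mu(U_i)+W,\qquad\beta_\mu(U)\leq\max_i\beta_\mu(U_i)+2W.$$}
\begin{proof}
It is enough to prove the inequalities when all $\beta_\mu(U_i)$ are finite. Finiteness for every region then follows by cutting it along a fine grid and using Lemma \ref{small}.

Suppose first that $U$ is the disjoint union of $U_1$ and $U_2$. Then $\Y(U)=Y_1\times Y_2$, where $Y_i=\Y(U_i)$, and $F=F_1+F_2$. We compare $V=S_*(Y_1\times Y_2)$ with $V'=S_*(Y_1)\otimes S_*(Y_2)$.

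The Eilenberg--Zilber theorem provides natural augmentation-preserving chain maps $A_0:V\to V'$ and $B:V'\to V$, and a natural homotopy $K_0$ with $[\partial,K_0]=1+BA_0$. By naturality they commute with $T$, and $B$ does not raise levels. For the same reason, if $\sigma=(\sigma_1,\sigma_2)$ is a singular simplex, then $A_0\sigma$ and $K_0\sigma$ have level at most $\ell(\sigma_1)+\ell(\sigma_2)$.

Given $\eta>0$, cover $Y_1\times Y_2$ by the invariant open sets $\{F_1\in J_1,F_2\in J_2\}$, where $J_1,J_2$ are open intervals of length $\eta/2$. Call $\sigma$ small if its image lies in one of these sets. In that case $\ell(\sigma_1)+\ell(\sigma_2)\leq\ell(\sigma)+\eta$.

Iterated barycentric subdivision, as in the proof of \cite[Proposition 2.21]{hatcher}, gives a chain map $G$ from $V$ to the span of the small simplices and a homotopy $K_1$ with $[\partial,K_1]=1+G$. The chains $G\sigma$ and $K_1\sigma$ lie in the image of $\sigma$. Both maps commute with $T$, because $\sigma$ and $T\sigma$ need the same number of subdivisions.

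Lemma \ref{transfer} now applies to $A=A_0G$, $B$, and $K=K_1+K_0G$, with $a=\eta$ and $b=0$. Letting $\eta\to0$ and using the K\"unneth Formula \ref{kunneth} proves this case. By induction, the theorem holds whenever $\Sigma$ is empty.

In general, set $U'=\bigcup U_i$. Restriction is a continuous equivariant map $\Y(U)\to\Y(U')$ that does not raise $F$. In the other direction,
$$(u,m)\mapsto(u,m+\Hn\llcorner\Sigma)$$
is a continuous equivariant map $\Y(U')\to\Y(U)$ that raises $F$ by $W$. Their composition on $\Y(U)$ leaves $u$ unchanged. Linear interpolation of the measures joins it to the identity, through equivariant maps that raise $F$ by at most $W$. Lemma \ref{transfer}, with $a=0$ and $b=W$, completes the proof.
\end{proof}

\subsection{Corollary}\label{bounds}
{\em
\begin{itemize}
\item[(i)] If $g\leq\kappa^2g_0$ and each component of $U$ lies in a cube of side $\rho$, then $\beta(U)\leq4(n+1)(\kappa\rho)^n$.
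\item[(ii)] If $U$ is Euclidean, then $\Upsilon_\mu(U)\leq C(n)\mu^{-1/n}\vol(U)$.
\end{itemize}}
\begin{proof}
(i) Separating the components costs nothing, so we may assume that $U$ lies in one cube. Bisecting the cube in every direction cuts $U$ at a cost of at most $(n+1)(\kappa\rho)^n$. Repeat this with a piece of largest depth. After $k$ steps, with $k$ so large that Lemma \ref{small} applies, we have
$$\beta_\mu(U)\leq2(n+1)(\kappa\rho)^n\sum_{j=0}^{k-1}2^{-jn}+c_n(2^{-k}\kappa\rho)^n.$$
Let $k\to\infty$.

(ii) Cut $U$ along a cubical grid of mesh $\rho$, where $c_n\rho^n=\mu/2$. All pieces have $\Upsilon_\mu=0$. The average of the cost over all translates of the grid is $(n+1)\vol(U)/\rho$.
\end{proof}

We can now return to the widths. Set
$$\Upsilon^*(U,p)=\inf_{\mu>0}\,\big(\Upsilon_\mu(U)+\mu p\big).$$

\subsection{Duality Theorem}\label{duality}
{\em For every region $U$ and every $p\in\N$,
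$$\Upsilon^*(U,p)-\beta(U)\leq w_p(U)\leq\Upsilon^*(U,p).$$}
\begin{proof}
Let $z=\sum c_jt^j$ be a cycle of degree $0$ with $\eps(z)=1$. Then $c_0,\ldots,c_p$ satisfy \eqref{ladder} and have level at most $\ell_\mu(z)+\mu p$. This proves the upper bound.

Suppose that the lower bound fails, and write $\beta=\beta(U)$. Then there are chains $c_0,\ldots,c_p$ of level at most $L$ satisfying \eqref{ladder}, and $\eta>0$, such that
\begin{equation}\label{contradiction}
L+\beta+2\eta<\Upsilon_\mu(U)+\mu p\quad\mbox{for all }\mu>0.
\end{equation}
Consider the finite sums
$$z_0=\sum_{j=0}^pc_jt^j,\qquad y=dz_0=(1+T)c_p\,t^{p+1}.$$
For every $\mu$ we have $\ell_\mu(z_0)\leq L$ and $\ell_\mu(y)\leq L-\mu p$.

Set $\mu_i=i\eta/p$ for $i\geq0$. For $i\geq1$ choose a contraction $(e_i,f_i,H_i)$ for the parameter $\mu_i$ with $\ell_{\mu_i}(H_i)\leq\beta+\eta$, and put $z_i=H_iy$. Since $dy=0$ and $f_i(y)=f_i(dz_0)=0$, we have
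\begin{equation}\label{fillings}
dz_i=y,\qquad\ell_{\mu_i}(z_i)\leq L+\beta+\eta-\mu_ip.
\end{equation}

Elements of degree $0$ contain only nonnegative powers of $t$. So, as $\mu$ increases, the space $\hat V_0$ grows and $\ell_\mu$ decreases. Hence for every $i\geq0$ the sum $z_i+z_{i+1}$ is a cycle for the parameter $\mu_{i+1}$, and by \eqref{contradiction}
$$\ell_{\mu_{i+1}}(z_i+z_{i+1})\leq L+\beta+\eta-\mu_ip=L+\beta+2\eta-\mu_{i+1}p<\Upsilon_{\mu_{i+1}}(U).$$
The definition of $\Upsilon$ forces $\eps(z_i+z_{i+1})=0$. Since $\eps(z_0)=1$, we get $\eps(z_i)=1$ for all $i$. By \eqref{positive}, $\ell_{\mu_i}(z_i)\geq0$ for all $i\geq1$. This contradicts \eqref{fillings} when $i$ is large.
\end{proof}

\section{Remainder for flat spaces}\label{domains}

All regions in this section are Euclidean. A {\em tile} is a bounded open convex polytope that tiles $\R^{n+1}$ by congruent copies.

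\subsection{Lemma}\label{tiles}
{\em There is $\theta=\theta(n)\geq0$ such that the quantity
$$R_\mu(U)=\Upsilon_\mu(U)-\theta\mu^{-1/n}\vol(U)$$
satisfies $-\frac12\Hn(\partial P)\leq R_\mu(P)\leq0$ for every tile $P$ and every $\mu>0$.}
\begin{proof}
Fix $\mu$ and $P$, and let $Q_s$ be an open cube of side $s$. The tiling cuts $Q_s$ into $N=s^{n+1}/\vol(P)+O(s^n)$ whole tiles and $O(s^n)$ truncated ones. The cost is $\frac N2\Hn(\partial P)+O(s^n)$. By Corollary \ref{bounds} (ii), the truncated tiles contribute $O(s^n)$ to the sums in Theorem \ref{additivity}. Thus
$$\frac{\Upsilon_\mu(P)}{\vol(P)}\leq\liminf_{s\to\infty}\frac{\Upsilon_\mu(Q_s)}{s^{n+1}}\leq\limsup_{s\to\infty}\frac{\Upsilon_\mu(Q_s)}{s^{n+1}}\leq\frac{\Upsilon_\mu(P)+\frac12\Hn(\partial P)}{\vol(P)}.$$
Taking larger and larger cubes for $P$ shows that the limit exists. By \eqref{scaling} it has the form $\theta\mu^{-1/n}$.
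\end{proof}

Theorem \ref{additivity} gives, for every cutting of cost $W$,
\begin{equation}\label{R.cut}
|R_\mu(U)|\leq\sum_i|R_\mu(U_i)|+W.
\end{equation}
Most simplices are not tiles, and filling one with cubes would lose a logarithm. We avoid this loss by using halves of parallelepipeds along the facets.

\subsection{Lemma}\label{simplex}
{\em Every open simplex $\Delta\subset\R^{n+1}$ satisfies $|R_\mu(\Delta)|\leq C(n)\diam(\Delta)^n$ for all $\mu>0$.}
\begin{proof}
Write $\Delta=A(\Delta_0)$, where $\Delta_0=\{1>x_1>\cdots>x_{n+1}>0\}$ and $A$ is affine with Lipschitz constant at most $C\diam(\Delta)$. Let $q\subset I^{n+1}$ be an open dyadic cube of side $2^{-k}$ with lowest corner $2^{-k}(j_1,\ldots,j_{n+1})$. It meets $\Delta_0$ exactly when $j_1\geq\cdots\geq j_{n+1}$, and then
$$q\cap\Delta_0=\{x\in q:x_i>x_{i+1}\mbox{ whenever }j_i=j_{i+1}\}.$$
Call such a cube bad if $j_i=j_{i+1}$ for at least two values of $i$, and good otherwise. There are at most $C2^{k(n-1)}$ bad cubes of side $2^{-k}$.

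If $q$ is good, then $A(q\cap\Delta_0)$ is a parallelepiped, or one of the two halves of a parallelepiped cut by a hyperplane through its center. The reflection in the center exchanges the halves. In both cases $A(q\cap\Delta_0)$ is a tile.

Start with the unit cube and subdivide bad cubes dyadically until they have side $2^{-l}$. The sets $A(q\cap\Delta_0)$ form a cutting of $\Delta$, and at most $C2^{k(n-1)}$ of them come from cubes of side $2^{-k}$. Their total boundary area is at most
$$C\sum_{k\geq0}2^{k(n-1)}\big(2^{-k}\diam(\Delta)\big)^n\leq C\diam(\Delta)^n.$$
This bounds the cost and, by Lemma \ref{tiles}, the contribution of the good cubes to \eqref{R.cut}. The remaining bad pieces have total volume $O(4^{-l})$. By Corollary \ref{bounds} (ii), their contribution tends to $0$ as $l\to\infty$ with $\mu$ fixed.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Set $a=(n+1)(\theta/n)^{n/(n+1)}$. For $v\geq0$ we have
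\begin{equation}\label{legendre}
\inf_{\mu>0}\big(\theta\mu^{-1/n}v+\mu p\big)=a\,v^{\frac n{n+1}}p^{\frac1{n+1}}.
\end{equation}

(i) Let $Q$ be the open unit cube. Proposition \ref{placement} gives $\omega_p(I^{n+1})=w_p(Q)$. We have $-(n+1)\leq R_\mu(Q)\leq0$ by Lemma \ref{tiles}, and $\beta(Q)\leq4(n+1)$ by Corollary \ref{bounds}. The Duality Theorem \ref{duality} and \eqref{legendre} give
$$a\,p^{\frac1{n+1}}-5(n+1)\leq\omega_p(I^{n+1})\leq a\,p^{\frac1{n+1}}.$$
In particular $a=a(n)$, and (i) follows. In the same way, every Euclidean region satisfies
\begin{equation}\label{euclidean}
\Big|w_p(U)-a(n)\vol(U)^{\frac n{n+1}}p^{\frac1{n+1}}\Big|\leq\sup_\mu|R_\mu(U)|+\beta(U).
\end{equation}

(ii) Divide the polyhedron, or a Dirichlet fundamental polytope of the flat manifold, into finitely many small simplices. Let $U$ be the union of their interiors. It has a placement in $M$ whose complement has finite $\Hn$-measure, so $\omega_p(M)=w_p(U)+O(1)$ by Proposition \ref{placement}. The right side of \eqref{euclidean} is finite by \eqref{R.cut}, Lemma \ref{simplex}, and Corollary \ref{bounds}.

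(iii) Let $p$ be large and choose $l$ with $2^{l-1}<p^{1/(n+1)}\leq2^l$. Start with the unit grid, and subdivide dyadically every cube whose closure meets $\partial\Omega$, stopping at side $2^{-l}$. Let $U^-$ be the union of the resulting open cubes contained in $\Omega$, and $U^+$ the union of those that meet $\Omega$.

Since $\partial\Omega$ is Lipschitz, $U^+$ contains at most $C2^{kn}$ cubes of side $2^{-k}$ for each $0\leq k\leq l$, where $C=C(\Omega)$. So these cubes have total boundary area at most $Cl$. The cubes of $U^+\setminus U^-$ all have side $2^{-l}$, so $|\vol(U^\pm)-\vol(\Omega)|\leq C2^{-l}$. Proposition \ref{placement} gives
$$w_p(U^-)\leq\omega_p(\Omega)\leq w_p(U^+)+Cl.$$
Also $|R_\mu(U^\pm)|\leq Cl$ by Lemma \ref{tiles}, and $\beta(U^\pm)\leq4(n+1)$. From \eqref{euclidean} we obtain $|\E_p(\Omega)|\leq C(2^{-l}p^{1/(n+1)}+l)\leq C\log p$. \qed

\section{Remainder for compact manifolds}\label{manifolds}

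Now $M$ is a compact connected smooth Riemannian manifold, and constants may depend on $M$. The following lemma is a form of the secant approximation of a smooth triangulation \cite{munkres}. Its proof is in Appendix \ref{appendix}.

\subsection{Lemma}\label{triangulation}
{\em Let $r=1/k$, with $k\in\N$ sufficiently large. There is a region $(U,g)$ with a placement $\phi:U\to\inte M$ such that $\Hn(\inte M\setminus\phi(U))\leq C/r$ and the following hold.
\begin{itemize}
\item[(i)] The components of $U$ are at most $Cr^{-n-1}$ open simplices $\Delta_i$, each of diameter at most $Cr$.
\item[(ii)] On $\Delta_i$ we have $(1+\delta_i)^{-2}g_0\leq g\leq(1+\delta_i)^2g_0$, where
$$0\leq\delta_i\leq Cr\quad\mbox{and}\quad\sum_i\delta_i\vol(\Delta_i,g_0)\leq Cr^2.$$
\end{itemize}}

\subsection{Proof of Theorem \ref{main1}}

Take $U$ from Lemma \ref{triangulation}. By \eqref{scaling}, $\Upsilon_\mu(\Delta_i,g)$ lies between the values of $\Upsilon_\mu$ on the Euclidean simplices $(1+\delta_i)^{-1}\Delta_i$ and $(1+\delta_i)\Delta_i$. The volumes of these simplices differ from $\vol(\Delta_i,g)$ by at most $C\delta_i\vol(\Delta_i,g_0)$.

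Apply Lemma \ref{simplex} to them and sum over $i$, using Theorem \ref{additivity}. For all $\mu>0$ we get
$$\theta\mu^{-1/n}\big(\vol(M)-Cr^2\big)-\frac Cr\leq\Upsilon_\mu(U)\leq\theta\mu^{-1/n}\big(\vol(M)+Cr^2\big)+\frac Cr.$$
Corollary \ref{bounds} gives $\beta(U)\leq C$. So Proposition \ref{placement} and the Duality Theorem \ref{duality} give $|\omega_p(M)-\Upsilon^*(U,p)|\leq C/r$. By \eqref{legendre},
$$|\E_p(M)|\leq C\Big(r^2p^{\frac1{n+1}}+\frac1r\Big).$$
For large $p$ we choose $1/r=\lceil p^{1/(3n+3)}\rceil$. The finitely many remaining values of $p$ are covered by enlarging $C$. \qed

\subsection{Proof of Theorem \ref{main3}}

Fix one region $U$ as in Lemma \ref{triangulation}, and set $W=\Hn(\inte M\setminus\phi(U))$. The function $\varphi(p)=\Upsilon^*(U,p)$ is an infimum of affine functions of $p$, hence concave. Proposition \ref{placement} and Theorem \ref{duality} give
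$$\varphi(p)-\beta(U)\leq\omega_p(M)\leq\varphi(p)+W.$$

Each simplex has $k$ lifts to a cover $\tilde M$ of degree $k$. So the union $\tilde U$ of $k$ disjoint translates of $U$ has a placement in $\tilde M$ whose complement has area $kW$. By Theorem \ref{additivity}, $\Upsilon_\mu(\tilde U)=k\Upsilon_\mu(U)$ and $\beta(\tilde U)\leq\beta(U)$. Therefore $\Upsilon^*(\tilde U,kp)=k\varphi(p)$ and
$$k\varphi(p)-\beta(U)\leq\omega_{kp}(\tilde M)\leq k\varphi(p)+kW.$$
The theorem follows with $C=W+\beta(U)$. \qed

\appendix
\section{}\label{appendix}

\begin{proof}[Proof of Lemma \ref{triangulation}]
Extend $M$ to a closed connected Riemannian manifold $\bar M$ of the same dimension, and embed $\bar M$ isometrically in some $\R^J$. Let $\Pi$ be the nearest point projection onto $\bar M$, defined near $\bar M$. Fix a smooth triangulation $\psi:\mathcal K\to M$ \cite{munkres}.

Take the $k$-th edgewise subdivision of $\mathcal K$ with respect to an ordering of its vertices \cite{eg}. It divides each top simplex into $k^{n+1}$ simplices. After dilation by $k$, these belong to a finite set of congruence classes that does not depend on $k$.

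Let $\psi_r:\mathcal K\to\R^J$ be affine on each small simplex and agree with $\psi$ at its vertices. By Taylor's formula, on each small simplex
\begin{equation}\label{secant}
|\psi_r-\psi|\leq Cr^2,\qquad|d\psi_r-d\psi|\leq Cr.
\end{equation}
Let $\chi$ be the piecewise affine function equal to $0$ at the vertices of the subdivision in $\partial\mathcal K$ and to $1$ at all other vertices. Then $|d\chi|\leq C/r$. So the map
$$\tilde\psi=\Pi\circ\big(\psi+\chi(\psi_r-\psi)\big)$$
satisfies \eqref{secant} in place of $\psi_r$, and it agrees with $\psi$ on $\partial\mathcal K$.

Extend $\tilde\psi\circ\psi^{-1}$ by the identity to a map $\Psi:\bar M\to\bar M$. The map $\Psi-\mathrm{id}:\bar M\to\R^J$ has Lipschitz constant $O(r)$. For small $r$ it follows that $\Psi$ is a bi-Lipschitz embedding, and it is onto by invariance of domain. As $\Psi$ fixes $\bar M\setminus M$, it maps $M$ onto $M$. Thus $\tilde\psi:\mathcal K\to M$ is a bi-Lipschitz homeomorphism.

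For each small open top simplex $\sigma_i$, the set $\Delta_i=\psi_r(\sigma_i)$ is a nondegenerate flat simplex by \eqref{secant}. On $\Delta_i$ define $\phi=\tilde\psi\circ(\psi_r|_{\sigma_i})^{-1}$, and let $g$ be the pullback metric. Moving the $\Delta_i$ isometrically to disjoint positions in $\R^{n+1}$ gives $U$. Property (i) holds, and the images of the faces have total area at most $Cr^{-n-1}r^n=C/r$.

The differential of $\phi$ differs by $O(r)$ from that of the inclusion $\Delta_i\subset\R^J$. So we may always take $\delta_i=Cr$. We use this value for the simplices with a vertex in $\partial\mathcal K$, whose total volume is $O(r)$.

On every other simplex $\chi=1$, and so $\phi=\Pi|_{\Delta_i}$. Let $x=\psi_r(y)\in\Delta_i$. By \eqref{secant}, $d\Pi_x$ differs by $O(r^2)$ from the orthogonal projection onto $T_{\psi(y)}\bar M$, and a unit vector $v$ tangent to $\Delta_i$ makes an angle $O(r)$ with that space. Hence $|d\Pi_x(v)|=1+O(r^2)$, and we may take $\delta_i=Cr^2$. This proves (ii).
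\end{proof}

\begin{thebibliography}{99}

\bibitem{cm} O. Chodosh and C. Mantoulidis, {\em The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023), 245--342.

\bibitem{courant} R. Courant, {\em \"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik}, Math. Z. 7 (1920).

\bibitem{crainic} M. Crainic, {\em On the perturbation lemma, and deformations}, arXiv:math/0403266.

\bibitem{dh} A. De Rosa and A. Halavati, {\em The anisotropic Weyl law and Grassmannian equidistribution}, arXiv:2610.18599.

\bibitem{eg} H. Edelsbrunner and D. Grayson, {\em Edgewise subdivision of a simplex}, Discrete Comput. Geom. 24 (2000).

\bibitem{edtmair} O. Edtmair, {\em Packing stability and the subleading asymptotics of symplectic Weyl laws}, arXiv:2509.15390.

\bibitem{ep} M. Entov and L. Polterovich, {\em Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009).

\bibitem{federer} H. Federer, {\em Geometric measure theory}, Springer, 1969.

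\bibitem{gromov} M. Gromov, {\em Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003).

\bibitem{guth} L. Guth, {\em Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem{gl} L. Guth and Y. Liokumovich, {\em Parametric inequalities and Weyl law for the volume spectrum}, Geom. Topol. 29 (2025), 863--902.

\bibitem{hatcher} A. Hatcher, {\em Algebraic topology}, Cambridge University Press, 2002.

\bibitem{hormander} L. H\"ormander, {\em The spectral function of an elliptic operator}, Acta Math. 121 (1968).

\bibitem{lmn} Y. Liokumovich, F. C. Marques, and A. Neves, {\em Weyl law for the volume spectrum}, Ann. of Math. (2) 187 (2018), 933--961.

\bibitem{mn} F. C. Marques and A. Neves, {\em Morse index of multiplicity one min-max minimal hypersurfaces and topology}, Adv. Math. 378 (2021).

\bibitem{marxkuo} J. Marx-Kuo, {\em The $p$-widths of the hemisphere}, arXiv:2603.17734.

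\bibitem{munkres} J. Munkres, {\em Elementary differential topology}, Ann. of Math. Studies 54, Princeton University Press, 1966.

\bibitem{oss} P. Ozsv\'ath, A. Stipsicz, and Z. Szab\'o, {\em Concordance homomorphisms from knot Floer homology}, Adv. Math. 315 (2017).

\bibitem{polya} G. P\'olya, {\em On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. (3) 11 (1961).

\bibitem{seidel} P. Seidel, {\em The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015).

\bibitem{staffa} B. Staffa, {\em Weyl law for $1$-cycles}, arXiv:2410.23192.

\bibitem{sun} A. Sun, {\em Widths of two-dimensional tori and their finite quotients}, arXiv:2611.41775.

\bibitem{usher} M. Usher, {\em Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 46 (2013).

\bibitem{wu} X. Wu, {\em Weyl law for the $p$-width of $k$-cycles}, arXiv:2612.08553.

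\bibitem{yang} C.-T. Yang, {\em On theorems of Borsuk--Ulam, Kakutani--Yamabe--Yujob\^o and Dyson, I}, Ann. of Math. (2) 60 (1954).

\end{thebibliography}

\end{document}
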